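\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\TK}{T_{\rm K}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Exact Solution of the Spin-Boson Model with Critical Infrared Divergence in the Scaling Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two-level atom coupled to a massless Bose field through a coupling function that behaves like $|k|^{-1/2}$ at small momenta. Rigorous work on this model has mainly addressed the existence of a ground state. Here the model is solved in the limit in which the level splitting is small compared with the ultraviolet cutoff, for every dimensionless coupling $0<\alpha<1$ and a general cutoff function. The ground state energy in an external field converges to an explicit integral over the solution of $X-X^\alpha=k^2+h^2/4$. At positive temperature the normalized partition function converges to a Stokes multiplier of a Schr\"odinger equation. These formulas have been predicted from the Bethe ansatz for the Kondo problem and from conformal field theory. The proof rests on a multiscale analysis that gives bounds for complex $\alpha$, uniformly in the cutoff and the temperature.
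\end{abstract}

\section{Introduction}

The spin-boson model describes a two-level atom, or qubit, in a massless Bose field. Its physical coupling function behaves like $|k|^{-1/2}$ as the photon momentum $k$ tends to zero. This behavior is called \textit{critical} in spectral theory and \textit{Ohmic} in condensed matter physics. Every octave of photon energies then acts on the atom with the same dimensionless strength $\alpha$.

The mathematical literature has concentrated on binding. Hasler and Herbst \cite{HH} proved that a ground state exists at small coupling, and Bach, Ballesteros, K\"onenberg and Menrath \cite{BBKM} obtained it by a multiscale construction. A non-perturbative criterion was given in \cite{HHS}, and the absence of a ground state at large coupling was proved in \cite{BHKP}. The underlying phase transition had been studied by Spohn and D\"umcke \cite{SD,Sp}. None of these results computes the ground state energy outside perturbation theory.

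In physics the model is mostly used in the \textit{scaling limit}, where the level splitting $\Delta$ is much smaller than the ultraviolet cutoff $\kappa$. In this limit the localization transition is expected at $\alpha=1$. For $\alpha<1$ all low-energy properties should be universal functions of one energy, the Kondo scale $\TK\sim\Delta(\Delta/\kappa)^{\alpha/(1-\alpha)}$ \cite{AYH,Leg}. These functions were predicted from the Bethe ansatz for the Kondo model \cite{An,TW,Po,CZ}. That derivation uses a special integrable regularization and hypotheses on the Bethe roots, and it reaches the spin-boson Hamiltonian through bosonization and an appeal to universality. A second approach \cite{FLS1,FLS2,BLZ1,DT,BLZ2} starts from integrals without cutoff. They converge only for $\alpha<1/2$ and are continued analytically beyond.

To our knowledge, these predictions have not been proved for the spin-boson Hamiltonian. The Ohmic coupling lies just outside the class for which the cutoff can be removed by subtracting a self-energy \cite{DM,FH}; see \cite{FHV} for a wave function renormalization. Rigorous results exist for two related models, a hierarchical Kondo model \cite{BGJ} and the boundary sine-Gordon model \cite{LRV}.

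In the present paper we prove universality and the predicted formulas for all $0<\alpha<1$, at zero and at positive temperature. The main new ingredient is a bound for \textit{complex} $\alpha$ that is uniform in the cutoff and in the temperature. It matters most for $\alpha\geq1/2$, where the perturbation series has ultraviolet divergences in a number of orders that grows without bound as $\alpha\to1$. Once this bound is available, Vitali's theorem transfers both the existence and the value of the limit from $\alpha<1/2$ to the whole range.

Several ideas are taken from earlier work. The successive elimination of close pairs of spin flips goes back to Anderson, Yuval and Hamann \cite{AYH}, and our multiscale analysis is a polymer renormalization in the style of \cite{BY,DH}. The use of Jack polynomials is due to Fendley, Lesage and Saleur \cite{FLS1}. The functional relation \eqref{TQ} was found in \cite{BLZ1,FLS2}, and its connection with a differential equation in \cite{DT,BLZ2}. Section~\ref{sec3} gives a self-contained derivation of what we need from this circle of ideas. A period integral equivalent to \eqref{magn} appears in \cite{FS}.

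\subsection{The Model}

The Hilbert space is $\CC^2\otimes\mathcal F[L^2(\RR^3)]$, where $\mathcal F$ denotes the bosonic Fock space. With the Pauli matrices $\sigma_1,\sigma_3$, the Hamiltonian is
\begin{equation}\label{ham}
H=\frac\Delta2\sigma_3-\frac h2\sigma_1+d\Gamma(|k|)+a^*(G)+a(G),\qquad
G(k)=g\,\frac{f(k/\kappa)}{4\pi\sqrt{|k|}}\,\sigma_1 .
\end{equation}
Here $\Delta>0$, and $h\in\RR$ is an external field. The cutoff function $f$ is real and measurable, and for some $\theta\in(0,1]$ it obeys
\begin{equation}\label{hypf}
|f(k)|\leq C(1+|k|)^{-2},\qquad |f(k)-1|\leq C|k|^\theta .
\end{equation}
Sharp and exponential cutoffs are both allowed. The operator studied in \cite{BBKM} has the form \eqref{ham} with $h=0$, up to an additive constant. We set
\[
\alpha:=\frac{g^2}{2\pi},\qquad E(h):=\inf\sigma(H).
\]

Let $F(\omega)$ be the mean of $f^2$ over the sphere of radius $\omega$. We define
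\begin{equation}\label{J}
J(t):=\int_0^\infty\omega F(\omega/\kappa)e^{-\omega|t|}\,d\omega,\qquad
\kappa_f:=\kappa\exp\int_0^\infty\frac{F(\omega)-e^{-\omega}}{\omega}\,d\omega ,
\end{equation}
and the Kondo scale
\begin{equation}\label{TK}
\TK:=\Big(\Gamma(1-\alpha)\,\frac{\Delta}{2\kappa_f^{\alpha}}\Big)^{1/(1-\alpha)} .
\end{equation}

At inverse temperature $\beta$ we use the standard path integral \cite{SD,Sp}. A \textit{path} is a function $\sigma$ with values $\pm1$ and a finite number $N(\sigma)$ of jumps. For paths on $\TT:=\RR/\beta\mathbb Z$, let $d\sigma$ be Lebesgue measure on the sets of jump times, summed over the two paths with given jumps. With $J_\beta(t):=\sum_{n\in\mathbb Z}J(t+n\beta)$ and a bounded function $b$ on $\TT$, we set
\begin{align}
U(\sigma)&:=\frac14\iint_{\TT^2}J_\beta(t-s)\big(1-\sigma(t)\sigma(s)\big)\,dt\,ds,\label{U}\\
Z_\beta[b]&:=\int\Big(\frac\Delta2\Big)^{N(\sigma)}\exp\Big(-\alpha U(\sigma)+\frac12\int_\TT b\,\sigma\Big)\,d\sigma .\label{Z}
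\end{align}
We write $Z_\beta(h)$ when $b$ is the constant $h$. Up to a factor independent of $h$, this is the partition function of $H$ divided by that of the free field. The ratio $Z_\beta[b]/Z_\beta(0)$ generates the Euclidean correlation functions of $\sigma_1$ at $h=0$.

The scaling limit is the limit $\Delta/\kappa\to0$, with energies measured in units of $\TK$. By a dilation, it is equivalent to
\begin{equation}\label{limit}
\kappa\to\infty,\qquad \Delta=\frac{2\kappa_f^\alpha}{\Gamma(1-\alpha)},\qquad\text{so that }\TK=1 .
\end{equation}

\subsection{Main Theorem and Outline of its Proof}

For real $k$ and $h$, let $X(k,h)$ be the unique solution $X\geq1$ of
\begin{equation}\label{curve}
X-X^\alpha=k^2+\frac{h^2}4 .
\end{equation}
For $0<\beta<\infty$ and $h\in\CC$, consider the differential equation
\begin{equation}\label{odeintro}
\Big(\frac{2\pi}\beta\Big)^2\psi''(x)=\Big(e^x-e^{\alpha x}-\frac{h^2}4\Big)\psi(x),\qquad x\in\CC .
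\end{equation}
Let $\psi_\pm(x;h)$ be nonzero solutions that tend to zero as $\re x\to\infty$ on the lines $\im x=\pm2\pi$. We normalize them so that $\psi_\pm(x;h)/\psi_\pm(x;0)\to1$ in this limit, and we denote their Wronskian by $W(h)$.

\begin{theorem}\label{main}
Let $0<\alpha<1$ and let $f$ satisfy \eqref{hypf}. The following statements hold in the scaling limit \eqref{limit}.
\begin{enumerate}
\item[(i)] For every $h\in\RR$,
\begin{equation}\label{energy}
E(h)-E(0)\ \longrightarrow\ -\frac1{2\pi}\int_\RR\log\frac{X(k,h)}{X(k,0)}\,dk .
\end{equation}
For $h>0$, the ground state magnetization $-2E'(h)$ converges to
\begin{equation}\label{magn}
m(h):=\frac h{2\pi}\int_\RR\frac{dk}{X(k,h)-\alpha X(k,h)^\alpha}.
\end{equation}
\item[(ii)] For every $0<\beta<\infty$ we have $W(0)\neq0$, and for every $h\in\CC$,
\[
\frac{Z_\beta(h)}{Z_\beta(0)}\ \longrightarrow\ \frac{W(h)}{W(0)} .
\]
\item[(iii)] For every $0<\beta<\infty$ and every bounded measurable $b$, the ratio $Z_\beta[b]/Z_\beta(0)$ converges to a limit that does not depend on $f$.
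\end{enumerate}
\end{theorem}

Thus the cutoff function enters only through the number $\kappa_f$ in \eqref{TK}. Using $X$ as the integration variable in \eqref{magn} gives the susceptibility of the limiting model,
\[
m'(0)=\frac{\Gamma\big(1+\frac1{2-2\alpha}\big)}{\sqrt\pi\;\Gamma\big(1+\frac\alpha{2-2\alpha}\big)} .
\]
At $\alpha=1/2$ one recovers the free-fermion formula $m(h)=\frac2\pi\arctan h$. For large $h$, Lagrange inversion of \eqref{curve} gives the convergent series
\begin{equation}\label{series}
m(h)=\frac1{\sqrt\pi}\sum_{n=0}^\infty\frac{(-1)^n\,\Gamma(\frac12+a_n)}{n!\,\Gamma(1-n\alpha)}\Big(\frac h2\Big)^{-2a_n},\qquad a_n:=n(1-\alpha).
\end{equation}

The proof has three parts. In Section~\ref{sec2} we include the interaction scale by scale, from times of order $1/\kappa$ up to a fixed time much shorter than $1/\TK$. The weight of a single jump grows like $L^{1-\re\alpha}$ with the scale $L$. We show that, after one constant has been extracted at each step, everything else is bounded by the square of this weight. A cluster expansion in a strong field then gives bounds that are uniform in $\kappa$ and $\beta$ (Proposition~\ref{uniform}).

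In Section~\ref{sec3} we take $\alpha<1/2$. The cutoff can then be removed in each order of the expansion in $\Delta$, and we compute all the coefficients (Propositions~\ref{stokes} and~\ref{lowT}).

In Section~\ref{sec4}, Vitali's theorem in the variable $\alpha$ extends these results to $\alpha<1$. At zero temperature they hold at first only in strong fields. The Lee-Yang theorem extends them to all $h>0$.

\subsection{Prospective Generalizations}

Our estimates are not uniform as $\alpha\to1$, and we do not treat $\alpha=1$, which corresponds to the isotropic Kondo model. There the weight of a jump is marginal and would have to be followed to second order. The expected answer is the limit of \eqref{magn} in which \eqref{curve} becomes $X\log X=k^2+h^2/4$, after rescaling $k$ and $h$.

At zero temperature we identify $m'(0)$ as the slope of the limiting curve. We do not prove that this derivative commutes with the limit $\kappa\to\infty$. Real-time dynamics is not considered.

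\section{The Sequence of Effective Measures}\label{sec2}

In this section we prove the uniform bounds. Section~\ref{s21} states them and introduces the norms. Section~\ref{s22} analyzes one change of scale and iterates it, and Section~\ref{s23} treats the last scale.

\subsection{Notation and Standard Results}\label{s21}

Fix $\alpha_0\in(\frac12,1)$ and set $\cD:=\{\alpha\in\CC:0<\re\alpha<\alpha_0,\ |\im\alpha|<1\}$. Constants $c,C$ depend only on $f$ and $\alpha_0$, unless subscripts indicate otherwise. From \eqref{hypf} we have $\kappa^{-2}J(t/\kappa)=t^{-2}+O(t^{-2-\theta})$ as $t\to\infty$. Hence
\begin{equation}\label{Jbounds}
0\leq J(t)\leq\frac C{t^2},\qquad
\Big|\int_0^LrJ(r)\,dr-\log(\kappa L)\Big|\leq C\quad\text{if }\kappa L\geq1 .
\end{equation}

For $\alpha,\Delta>0$, the measure in \eqref{Z} is a limit of ferromagnetic Ising measures \cite{SD}. We use two standard consequences. First, by the Lee-Yang theorem \cite{LY}, the even entire function $Z_\beta(h)$ has only imaginary zeros. Second, for $h\geq0$ and fixed $\kappa$,
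\begin{equation}\label{FK}
-E(h)=\frac\alpha4\int_\RR J+\lim_{\beta\to\infty}\frac1\beta\log Z_\beta(h).
\end{equation}
For free boundary conditions on $[0,\beta]$, this is the Feynman-Kac formula combined with the positivity of the semigroup \cite{Sp,BHKP}. Periodizing the kernel changes $U$ by $O(\log\beta)$. Requiring $\sigma(0)=\sigma(\beta)$ costs at most a factor $2$, by Griffiths' inequality.

From now on we write
\[
\frac\Delta2=y\,\kappa_f^\alpha
\]
and regard $\alpha$ and $y$ as independent complex variables. For real parameters, $\TK^{1-\alpha}=y\,\Gamma(1-\alpha)$.

\begin{proposition}[Uniform Bounds]\label{uniform}
There are $A,y_0>0$ with the following property. For every $\kappa\geq1$ there is a zero-free holomorphic function $\cN$ on $\cD\times\{|y|<y_0\}$ such that, for all integers $\beta\geq3$:
\begin{enumerate}
\item[(a)] $|\cN^\beta Z_\beta[b]|\leq e^{C\beta(1+\|b\|_\infty)}$.
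\item[(b)] For $h$ in $\cG:=\{h\in\CC:\re h>A,\ |h|<3A\}$,
\[
\cN^\beta Z_\beta(h)=\exp\big(\beta h/2+\beta F_\beta\big),
\]
where $F_\beta$ is holomorphic in $(\alpha,y,h)$ and $|F_\beta|\leq1$.
\item[(c)] As $\beta\to\infty$, $F_\beta$ converges to a limit $F_\infty$, uniformly in $\alpha,y,h$ and $\kappa$.
\end{enumerate}
\end{proposition}

Let $\ell\geq2$ be an integer, to be chosen later. The \textit{scales} are the numbers $L=\ell^{-j}$, $j\in\mathbb N_0$, with $\kappa L\geq1$. An \textit{$L$-block} is an interval $[iL,(i+1)L)$. An \textit{arc} $I$ is a union of consecutive $L$-blocks of $\TT$, possibly all of them, and $|I|$ is the number of its blocks.

An \textit{activity} $K$ at scale $L$ assigns a finite complex measure $K(I)$ to each arc.
\begin{itemize}
\item If $I\neq\TT$, we lift $I$ to $\RR$, and $K(I)$ is a measure on paths on $\RR$ whose jumps all lie in $I$. We denote by $K(I)^{ab}$ its restriction to the paths with value $a$ to the left of $I$ and $b$ to the right.
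\item $K(\TT)$ is a measure on paths on $\TT$.
\end{itemize}
All our activities are covariant under translations by blocks and invariant under $\sigma\to-\sigma$.

Let $X$ be a union of blocks contained in an arc $I'$. We define $K(X;I')$ by \textit{gluing}: take the product of the measures $K(I)$ over the connected components $I$ of $X$, keep the tuples whose values agree across the gaps, and concatenate the paths. For $I'\neq\TT$ this gives a measure on paths on $\RR$. For $I'=\TT$ we glue cyclically and write $K(X)$. For $X=\emptyset$ the result is $\delta_++\delta_-$, the sum of the unit masses at the two constant paths.

The size of a measure $\mu$ on paths is measured through its moments:
\begin{equation}\label{norm}
|\mu|_L:=\sup_{n\geq0}\ \sup_{B_1,\dots,B_n}(2L)^{-n}\int_{B_1\times\dots\times B_n}\Big|\int\sigma(t_1)\cdots\sigma(t_n)\,\mu(d\sigma)\Big|\,dt ,
\end{equation}
where the $B_i$ are $L$-blocks. For paths on $\RR$ we set $\|\mu\|_L:=\sum_{a,b}|\mu^{ab}|_L$, and for paths on $\TT$ we set $\|\mu\|_L:=|\mu|_L$. With a large constant $\Theta$, the norm of an activity is
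\[
\nn K_L:=\sup_I\Theta^{|I|}\,\|K(I)\|_L .
\]
For a polynomial $V(\sigma)=v_0+\int v_1\sigma+\iint v_2\,\sigma\sigma$ we use the norm
\[
\|V\|_L:=|v_0|+2L\sum_B\sup_B|v_1|+(2L)^2\sum_{B,B'}\sup_{B\times B'}|v_2| .
\]

\begin{lemma}\label{norms}
Let $L'=\ell L$.
\begin{enumerate}
\item[(a)] $|\mu|_{L'}\leq|\mu|_L$, and $|\mu|_L$ is at most the total variation of $\mu$.
\item[(b)] If measures $K(I)^{ab}$ with prescribed, matching boundary values are glued, the norm $|\cdot|_L$ of the result is at most the product of their norms.
\item[(c)] $|V\mu|_L\leq\|V\|_L|\mu|_L$. In particular $|e^V\mu|_L\leq e^{\|V\|_L}|\mu|_L$.
\item[(d)] Suppose that $\mu$ has total mass zero and is carried by paths that equal one given constant outside an arc of $k$ $L$-blocks. Then $|\mu|_{L'}\leq C(k/\ell)\,|\mu|_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by dividing $L'$-blocks into $L$-blocks. In (b) the moments factorize, and a block in a gap contributes the factor $1/2$. In (c) the moments of $V\mu$ are integrals of moments of $\mu$ with at most two more variables, and we estimate these block by block.

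For (d) we may assume $k\leq\ell/4$, by (a). Variables $t_i$ outside the arc change a moment only by a sign, and the moment vanishes if all variables are outside. The integral over $n$ $L'$-blocks is therefore at most
\[
|\mu|_L\sum_{j=1}^n\binom nj(2kL)^j(L')^{n-j}\leq|\mu|_L\cdot2kL\,n\Big(\frac{3L'}2\Big)^{n-1}.
\]
Dividing by $(2L')^n$ gives $(k/\ell)\,n(3/4)^{n-1}|\mu|_L$.
\end{proof}

\subsection{The Change of Scale}\label{s22}

For $0\leq L<L'\leq1$, let $U_{L,L'}$ be the energy \eqref{U} with $J_\beta$ replaced by $J(t)\mathbf 1_{L<|t|\leq L'}$. For paths on $\TT$, the difference $t-s$ is taken in $[-\beta/2,\beta/2]$. For paths on $\RR$, the integral extends over $\RR^2$. In this subsection $L'=\ell L$ and $\widetilde U:=U_{L,L'}$.

\begin{lemma}\label{interaction}
There is a constant $c$, independent of $\ell$, such that for $\alpha\in\cD$ and $X\neq\emptyset$
\begin{equation}\label{int1}
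\big\|e^{-\alpha\widetilde U}K(X;I')\big\|_L\leq\prod_Ie^{c|I|}\,\|K(I)\|_L ,
\end{equation}
where $I$ runs over the components of $X$. For an arc $I\neq\TT$ and $a\neq b$,
\begin{equation}\label{int2}
\big|e^{-\alpha\widetilde U}K(I)^{ab}\big|_L\leq\ell^{-\re\alpha}e^{c|I|}\,|K(I)^{ab}|_L .
\end{equation}
\end{lemma}

\begin{proof}
Fix the boundary values of all components, so that the path is deterministic outside $X$. Write $\widetilde U=u+V$, where $u\geq0$ is the contribution of the pairs $(t,s)$ with both points outside $X$. Then $V$ is a quadratic polynomial in the values of $\sigma$ on $X$. The kernel is bounded by $C\max(L,|t|)^{-2}$, so $\|V\|_L\leq C\sum_I|I|$. Since $|e^{-\alpha u}|\leq1$, Lemma~\ref{norms}(b) and (c) give \eqref{int1}.

In the situation of \eqref{int2}, with $k=|I|$, the bounds \eqref{Jbounds} give
\[
u=\int_L^{L'}(r-kL)_+\,J(r)\,dr\geq\log\ell-C-Ck .\qedhere
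\]
\end{proof}

We now define an activity $K'$ at scale $L'$. Fix an $L'$-block $B'$ and let
\begin{equation}\label{delta}
\delta:=\sum_{I\subset B'}\int e^{-\alpha\widetilde U(\sigma)}\,K(I)^{++}(d\sigma).
\end{equation}
By symmetry, $\delta$ does not depend on $B'$, and the boundary values $--$ give the same number. For a union $X$ of $L$-blocks, let $\overline X$ be the union of the $L'$-blocks that meet it. For an arc $I'$ at scale $L'$ we set
\begin{equation}\label{Kprime}
K'(I'):=\sum_{X,Y:\ \overline X\cup Y=I'}(-\delta)^{|Y|}\;e^{-\alpha\widetilde U}K(X;I'),
\end{equation}
where $Y$ runs over unions of $L'$-blocks and $|Y|$ is their number. Then
\begin{equation}\label{identity}
(1-\delta)^{\beta/L'}\,e^{-\alpha\widetilde U}\sum_XK(X)=\sum_{X'}K'(X'),
\end{equation}
where $X'$ runs over unions of $L'$-blocks. To see this, expand $(1-\delta)^{\beta/L'}=\sum_Y(-\delta)^{|Y|}$ and collect the terms with $\overline X\cup Y=X'$. Different components of $X'$ are separated by jump-free intervals of length at least $L'$. Hence $\widetilde U$ is a sum over these components, and the sum over $X,Y$ factorizes.

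\begin{lemma}\label{step}
Let $\Theta\geq8e^{2c}$. Then $K'=\mathcal LK+\mathcal Q(K)$, where $\mathcal L$ is linear and
\begin{equation}\label{steps}
\nn{\mathcal LK}_{L'}\leq C_\Theta\,\ell^{1-\re\alpha}\nn K_L,\qquad
\nn{\mathcal Q(K)}_{L'}\leq C_{\Theta,\ell}\,\nn K_L^2 .
\end{equation}
The second bound holds for $\nn K_L\leq c_{\Theta,\ell}$. Moreover $|\delta|\leq\ell\nn K_L$.
\end{lemma}

\begin{proof}
The bound on $\delta$ follows from \eqref{int1}, since for each $k$ at most $\ell$ arcs of $k$ blocks lie in $B'$. Call the components of $X$ and the blocks of $Y$ the \textit{objects} of a term in \eqref{Kprime}. We let $\mathcal LK$ consist of the terms with one object, and $\mathcal Q(K)$ of all others. An arc $I$ of $k$ blocks satisfies $|\overline I|\leq2+k/\ell$.

\textit{Linear terms with $|I'|=1$.} By \eqref{int2}, the parts with $a\neq b$ have total norm at most
\[
\sum_{k\geq1}\ell\cdot\ell^{-\re\alpha}e^{ck}\Theta^{-k}\nn K_L\leq\ell^{1-\re\alpha}\nn K_L .
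\]
By \eqref{delta}, the part with $a=b$ equals $\sum_{I\subset I'}(\mu_I-\mu_I(1)\,\delta_a)$, where $\mu_I:=e^{-\alpha\widetilde U}K(I)^{aa}$ and $\mu_I(1)$ is its total mass. Each summand has mass zero, and its $L$-norm is at most $2|\mu_I|_L$. By Lemma~\ref{norms}(d), the $L'$-norm of the sum is at most
\[
C\sum_{k\geq1}\ell\cdot\frac k\ell\,e^{ck}\Theta^{-k}\nn K_L\leq C\nn K_L .
\]

\textit{Linear terms with $|I'|\geq2$.} There are at most $3k$ arcs $I$ of $k$ blocks with $\overline I=I'$. Indeed, if $I'\neq\TT$, all of them contain the point between the first two blocks of $I'$. If $I'=\TT$, then $|I'|\geq3$, and $k\geq\ell(|I'|-2)$ is at least a third of the number of $L$-blocks. Therefore
\[
\Theta^{|I'|}\|\mathcal LK(I')\|_{L'}\leq\sum_{k\geq1}3k\,\Theta^{2+k/2}e^{ck}\Theta^{-k}\nn K_L\leq C_\Theta\nn K_L .
\]
This proves the first bound in \eqref{steps}.

\textit{Nonlinear terms.} Give an arc of $k$ blocks the weight $(2\Theta)^{2+k/\ell}e^{ck}\Theta^{-k}\nn K_L$, and a block of $Y$ the weight $2\Theta|\delta|$. The objects of a term cover $I'$. Hence, by \eqref{int1}, $\Theta^{|I'|}$ times the norm of a term is at most $2\cdot2^{-|I'|}$ times the product of the weights of its objects. The weights of all possible objects in $I'$ add up to at most $\eta|I'|$, where $\eta=C_{\Theta,\ell}\nn K_L$. For $\eta\leq1/2$ we obtain
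\[
\Theta^{|I'|}\|\mathcal Q(K)(I')\|_{L'}\leq2\cdot2^{-|I'|}\sum_{r\geq2}\frac{(\eta|I'|)^r}{r!}\leq C\eta^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{iteration}
Let $\Theta\geq8e^{2c}$. There are $\ell$ and $y_0>0$ such that, for $\kappa\geq1$, $\alpha\in\cD$ and $|y|<y_0$,
\begin{equation}\label{effective}
\cN^\beta\Big(\frac\Delta2\Big)^{N(\sigma)}e^{-\alpha U_{0,1}(\sigma)}\,d\sigma=\sum_XK_1(X)(d\sigma),
\end{equation}
where $K_1$ is an activity at scale $1$ with $\nn{K_1}_1\leq1$, and $\cN\neq0$. Both $\cN$ and $K_1$ are holomorphic in $(\alpha,y)$. Neither $\cN$ nor $K_1(I)$, for $I\neq\TT$, depends on $\beta$.
\end{lemma}

\begin{proof}
Choose $\ell$ so that $C_\Theta\leq\frac12\ell^{1-\alpha_0}$. Let $L_*$ be the smallest scale, so that $1\leq\kappa L_*<\ell$. Let $K_{L_*}(I)$ be the measure $(\Delta/2)^Ne^{-\alpha U_{0,L_*}}d\sigma$, restricted to the paths that have a jump in every block of $I$ and no jump elsewhere. Sorting paths by the set of blocks that contain jumps gives
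\[
(\Delta/2)^Ne^{-\alpha U_{0,L_*}}d\sigma=\sum_XK_{L_*}(X).
\]
We define $K_{\ell L}:=(K_L)'$, and we let $\cN$ be the product of the factors $(1-\delta)^{1/L'}$ over all steps. Then \eqref{effective} follows from \eqref{identity}. Holomorphy and independence of $\beta$ are clear from \eqref{delta} and \eqref{Kprime}. It remains to bound the norms.

Set $\epsilon_L:=|y|L^{1-\re\alpha}\leq y_0$. Let $P_L$ be the activity that vanishes unless $I$ is a single block, and that on a block consists of the paths with one jump, with density
\[
\frac\Delta2\exp\Big(-\alpha\int_0^LrJ(r)\,dr\Big).
\]
By \eqref{Jbounds}, $\nn{P_L}_L\leq C_1\epsilon_L$ with $C_1=C\Theta$. The activity $P_L$ does not contribute to $\delta$, and a path with one jump has $\widetilde U=\int_L^{L'}rJ(r)\,dr$. Hence $\mathcal LP_L=P_{L'}$.

We claim that $R_L:=K_L-P_L$ satisfies $\nn{R_L}_L\leq C_2\epsilon_L^2$, if $C_2$ is large and $y_0$ is then chosen small. At the first scale, $x:=|\Delta|L_*/2\leq C_\ell\,\epsilon_{L_*}$. The total variation of $R_{L_*}(I)$ is at most $2(e^x-1)^{|I|}$ for $|I|\geq2$, and at most $2(e^x-1-x)$ for $|I|=1$. So the claim holds for $L=L_*$.

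Suppose that it holds at scale $L$. Then $\nn{K_L}_L\leq2C_1\epsilon_L$ for small $y_0$. Since $R_{L'}=\mathcal LR_L+\mathcal Q(K_L)$, Lemma~\ref{step} gives
\[
\nn{R_{L'}}_{L'}\leq\Big(\tfrac12\ell^{2-2\re\alpha}C_2+4C_1^2C_{\Theta,\ell}\Big)\epsilon_L^2\leq C_2\epsilon_{L'}^2 ,
\]
provided that $C_2\geq8C_1^2C_{\Theta,\ell}$. This proves the claim. For small $y_0$ it implies $\nn{K_1}_1\leq1$, and $|\delta|<1$ at every step.
\end{proof}

\subsection{The Last Scale}\label{s23}

\begin{proof}[Proof of Proposition~\ref{uniform}]
The constants are chosen in the following order: first $A$, then $\Theta:=\max(8e^{2c},e^{7A})$, then $\ell$ and $y_0$ from Lemma~\ref{iteration}.

Let $U'':=U-U_{0,1}$. Its kernel $J''$ is bounded by $C(1+d)^{-2}$, where $d$ is the distance on $\TT$. By \eqref{effective},
\begin{equation}\label{last}
\cN^\beta Z_\beta[b]=\sum_X\int\exp\Big(-\alpha U''+\frac12\int b\,\sigma\Big)\,K_1(X)(d\sigma).
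\end{equation}
There are $2^\beta$ sets $X$, so (a) follows from Lemma~\ref{norms}(b) and (c).

For (b), put $n(t):=(1-\sigma(t))/2$. Then $\frac h2\int\sigma=\frac{\beta h}2-h\int n$, and
\[
U''=\Big(\int_{|t|>1}J\Big)\int n-\iint J''(t-s)\,n(t)n(s)=\sum_BV_B+\sum_{\{B,B'\}}V_{BB'} .
\]
Here $V_B$ depends only on the block $B$, and $V_{BB'}$ only on the distinct blocks $B,B'$. These polynomials vanish if $n=0$ on one of their blocks, and
\[
\|V_B\|_1\leq C,\qquad\|V_{BB'}\|_1\leq C(1+d(B,B'))^{-2}.
\]

In each term of \eqref{last}, fix the values of the path in the gaps. Let $S$ be the union of $X$ and of the gaps on which $\sigma=-1$. We sum over all terms with a given $S$ and include the factor $e^{-h\int n}$. The result is obtained by gluing measures $\widehat K(D)$ over the components $D$ of $S$, where $\widehat K(D)$ is carried by paths equal to $+1$ outside $D$. For $h\in\cG$ we have $\|h\int_Bn\|_1\leq6A$. Therefore
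\[
|\widehat K(D)|_1\leq\sum_{X\subset D}e^{-A|D\setminus X|}\big(e^{6A}/\Theta\big)^{|X|}\leq(2e^{-A})^{|D|}.
\]

Next we expand $\prod_{\{B,B'\}\subset S}\big(1+(e^{-\alpha V_{BB'}}-1)\big)$ into graphs. We group together blocks that are adjacent or joined by an edge. This gives
\[
e^{-\beta h/2}\cN^\beta Z_\beta(h)=\sum_{\{\gamma_i\}}\prod_iw(\gamma_i),
\]
where the sum runs over families of sets of blocks, no two of which overlap or are adjacent. The weight $w(\gamma)$ is the integral of $\prod_{B\subset\gamma}e^{-\alpha V_B}\sum_{\mathfrak g}\prod_{BB'\in\mathfrak g}(e^{-\alpha V_{BB'}}-1)$ against the glued measures $\widehat K(D)$ of the components of $\gamma$. The sum is over graphs $\mathfrak g$ on $\gamma$ that connect these components.

We estimate $w(\gamma)$ by Lemma~\ref{norms}, keep a spanning tree, and resum the remaining edges. This yields
\[
|w(\gamma)|\leq(Ce^{-A})^{|\gamma|}\sum_{\text{trees on }\gamma}\ \prod_{\text{edges }BB'}(1+d(B,B'))^{-2}.
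\]
The function $(1+d)^{-3/2}$ is summable, so Cayley's formula gives
\begin{equation}\label{KP}
\sum_{\gamma\supset B,\ |\gamma|=k}|w(\gamma)|\,(2+\operatorname{diam}\gamma)^{1/2}\leq(Ce^{-A})^k ,
\end{equation}
with $C$ independent of $A$. We fix $A$ so large that $3\sum_{k\geq1}(Ce^{1-A})^k\leq\frac12$. The theorem of Koteck\'y and Preiss \cite{KP} then shows that the sum over families is the exponential of a convergent cluster expansion, and that the clusters meeting a given block contribute at most $1$ in absolute value. This proves (b).

By translation invariance, $F_\beta$ is a sum over the clusters containing a fixed block, each divided by the number of blocks it covers. Because of the extra factor in \eqref{KP}, the same theorem bounds the contribution of clusters of diameter larger than $r$ by $Cr^{-1/2}$. For $\beta\geq10r$, the remaining clusters can be viewed as clusters on the line. Their sum is a bounded holomorphic function of finitely many weights $w(\gamma)$, with a Lipschitz constant that depends only on $r$. These weights depend on $\beta$ only through $J''$, which is within $C\beta^{-2}$ of its limit. Hence
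\[
|F_\beta-F_{\beta'}|\leq Cr^{-1/2}+C_r\beta^{-2}\qquad\text{for }\beta'\geq\beta\geq10r ,
\]
which proves (c).
\end{proof}

\section{The Model without Cutoff for $\alpha<1/2$}\label{sec3}

In this section we compute the limit $\kappa\to\infty$ of each Taylor coefficient of $Z_\beta$ in $y$. Series in $y$ are treated as formal power series. Section~\ref{s31} collects the facts about the differential equation. Section~\ref{s32} identifies the limit with a Stokes multiplier, and Section~\ref{s33} takes $\beta$ to infinity. We write $q:=e^{i\pi\alpha}$.

\subsection{Notation and Standard Results}\label{s31}

Let $0<\alpha<1$ and $z,p\in\CC$, and consider
\begin{equation}\label{ode}
\psi''=\Big(e^x+ze^{\alpha x}+\frac{p^2}4\Big)\psi .
\end{equation}
By Liouville-Green theory \cite[Ch.~6]{Ol}, there is a solution $\phi(x;z)$, entire in $x$, with
\[
\phi\sim V^{-1/4}\exp\Big(-\int^xV^{1/2}\Big),\qquad V:=e^x+ze^{\alpha x},
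\]
as $\re x\to\infty$. This relation is uniform in closed substrips of $|\im x|<3\pi$ and may be differentiated. With a fixed large lower limit of integration, $\phi$ is entire in $p^2$ and locally analytic in $(\alpha,z)$.

The functions $\phi_\pm(x):=\phi(x\mp2\pi i;q^{\pm2}z)$ also solve \eqref{ode}. They decay on the lines $\im x=\pm2\pi$, and their asymptotics do not depend on $p$. We denote their Wronskian by $\mathcal W(z,p)$. A real shift of $x$ turns \eqref{odeintro} into \eqref{ode} with
\begin{equation}\label{dictionary}
z=-\big(y\,\Gamma(1-\alpha)\big)^2\Big(\frac\beta{2\pi}\Big)^{2-2\alpha},\qquad p=-\frac{i\beta h}{2\pi},
\end{equation}
where $y\,\Gamma(1-\alpha)=1$ in the units \eqref{limit}. Hence $W(h)$ equals $\mathcal W(z,p)$ up to a nonzero factor independent of $h$.

\begin{lemma}\label{nonzero}
If $0<\alpha<1$ and $z<0$, then $\mathcal W(z,0)\neq0$.
\end{lemma}

\begin{proof}
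The function $\overline{\phi_+(\bar x)}$ is a multiple of $\phi_-$. So if $\mathcal W(z,0)=0$, a nonzero multiple $\psi$ of $\phi_+$ is real on $\RR$. As $\re x\to-\infty$ we then have $\psi=a+bx$, with $a,b$ real, up to exponentially small terms.

Choose $\vartheta$ with $\pi<\vartheta<\min(2\pi,\pi/\alpha)$, and set $u(x):=\psi(x+i\vartheta)$ for $x\in\RR$. Then $u$ decays at $+\infty$, and
\[
\big(\im u'\bar u\big)'=\big(e^x\sin\vartheta+ze^{\alpha x}\sin\alpha\vartheta\big)|u|^2 .
\]
The bracket is negative, so $\im u'\bar u$ has a strictly positive limit at $-\infty$. But this limit equals $-\vartheta b^2$.
\end{proof}

\textit{For the rest of Section~\ref{sec3} we assume $0<\alpha<1/2$.} We can then normalize $\phi\sim e^{-x/4}\exp(-2e^{x/2})$, and $\phi$ is entire in $z$. The leading terms of $\phi_+$ and $\phi_-$ cancel on the real axis. Therefore
\[
\phi_++\phi_-=S(z,p)\,\phi .
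\]
The \textit{Stokes multiplier} $S$ is entire in $(z,p^2)$. The Wronskian of $\phi_+$ and $\phi$ is a nonzero constant, so $S$ is a constant multiple of $\mathcal W$.

For $\re p>0$, let $\chi(x;z)$ be the solution with $\chi\sim e^{px/2}$ at $-\infty$. Let $Q(z,p)$ be the Wronskian of $\phi$ and $\chi$, divided by its value at $z=0$. That value is nonzero, because $\phi(x;0)$ is a multiple of the Bessel function $K_p(2e^{x/2})$. As $\re x\to-\infty$ we have $\phi(x;z)=(c(p)Q(z,p)+o(1))e^{-px/2}$, with $c(p)\neq0$. Consequently
\begin{equation}\label{TQ}
S(z,p)\,Q(z,p)=e^{i\pi p}Q(q^2z,p)+e^{-i\pi p}Q(q^{-2}z,p).
\end{equation}

\begin{lemma}\label{Qsum}
We have $Q(z,p)=\sum_nQ_n(p)z^n$, where
\begin{equation}\label{Qn}
Q_n(p)=\sum_{0\leq j_1\leq\dots\leq j_n}\ \prod_{i=1}^nv\big(j_i+\alpha(i-1)\big),\qquad
v(x):=\frac{\Gamma(x+\alpha)\,\Gamma(x+\alpha+p)}{\Gamma(x+1)\,\Gamma(x+1+p)} .
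\end{equation}
Each $Q_n$ is bounded and continuous on $\re p\geq0$, and \eqref{TQ} holds there as an identity of power series in $z$.
\end{lemma}

\begin{proof}
For $\re p\geq0$ we have $|v(x)|\leq C_\alpha(1+x)^{2\alpha-2}$, which is summable. So the sum in \eqref{Qn} is bounded and continuous there, and holomorphic for $\re p>0$. It therefore suffices to prove \eqref{Qn} for $p>0$.

With $\xi=j+\alpha n$, write the Frobenius series of $\chi$ as
\[
\chi(x;z)=\sum_{j,n\geq0}d_{j,n}\,\frac{\Gamma(p+1)\,z^n\,e^{(p/2+\xi)x}}{\Gamma(\xi+1)\,\Gamma(\xi+1+p)} .
\]
Equation \eqref{ode} becomes $d_{j,0}=1$ and $d_{j,n}=d_{j-1,n}+v(j+\alpha(n-1))\,d_{j,n-1}$, with $d_{-1,n}=0$. Hence $d_{j,n}$ tends to the right side of \eqref{Qn} as $j\to\infty$.

On the other hand, $\chi(x;z)/\chi(x;0)\to Q(z,p)$ as $x\to+\infty$, locally uniformly in $z$. By Laplace's method, the sum $\sum_je^{\xi x}/(\Gamma(\xi+1)\Gamma(\xi+1+p))$ is dominated by large $j$ in this limit, and its asymptotics do not depend on $n$. Thus $Q_n(p)=\lim_{j\to\infty}d_{j,n}$.
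\end{proof}

\subsection{Key Identities}\label{s32}

For a path on $\TT$, let $t_1<\dots<t_N$ be its jump times in $[0,\beta)$, and let $2e_i=\pm2$ be the jumps.

\begin{lemma}\label{nocutoff}
As $\kappa\to\infty$, every Taylor coefficient of $Z_\beta[b]$ in $y$ converges to the corresponding coefficient of
\begin{equation}\label{AY}
\cZ_\beta[b]:=\int y^{N}\prod_{i<j}\Big(\frac\beta\pi\sin\frac{\pi(t_j-t_i)}\beta\Big)^{2\alpha e_ie_j}\exp\Big(\frac12\int b\,\sigma\Big)\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The energy $U$ is a quadratic form that vanishes on constants, and $\sum e_i=0$. By polarization, $U=-\sum_{i<j}e_ie_j\,u(t_j-t_i)$, where $u(r)$ is the energy of a path with two jumps at distance $r$. We have
\[
u(r)=2\int_0^\infty F(\omega/\kappa)\frac{1-e^{-\omega r}}\omega\,d\omega-\int_0^r\!\!\int_0^r(J_\beta-J)(t-s)\,dt\,ds .
\]
By \eqref{J}, the first term is $2\log(\kappa_fr)+o(1)$. The kernel $J_\beta-J$ converges to $(\pi/\beta)^2\sin^{-2}(\pi t/\beta)-t^{-2}$. Hence
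\[
u(r)=2\log\Big(\kappa_f\frac\beta\pi\sin\frac{\pi r}\beta\Big)+o(1).
\]
Since $\sum_{i<j}e_ie_j=-N/2$, the integrand of \eqref{Z} converges to that of \eqref{AY}.

Let $d_i$ be half the distance from $t_i$ to the nearest other jump. In $U$, keep only the pairs that lie on opposite sides of some $t_i$ and within distance $d_i$ of it. By \eqref{Jbounds}, $U\geq\sum_i(\log(\kappa d_i)-C)$. Thus $\kappa_f^{\alpha N}e^{-\alpha U}\leq C^N\prod_id_i^{-\alpha}$. Each gap between jumps occurs at most twice in this product, which is therefore integrable. Dominated convergence applies.
\end{proof}

By scaling we may now take $\beta=2\pi$. For an integer $p\geq0$ and charges $e_i=\pm1$ at points $t_i$, with $\sum e_i=0$, define
\[
\rho(t,e):=e^{-ip\sum e_it_i}\prod_{i<j}\Big|2\sin\frac{t_i-t_j}2\Big|^{2\alpha e_ie_j}.
\]
Let $I_n$ be the sum, over all $e\in\{\pm1\}^{2n}$ with $\sum e_i=0$, of the integral of $\rho(t,e)$ over $0<t_1<\dots<t_{2n}<2\pi$. In contrast with \eqref{AY}, the charges need not alternate. The next lemma is due to Fendley, Lesage and Saleur \cite{FLS1}.

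\begin{lemma}\label{jack}
The integrals converge absolutely, and $I_n=(2\pi/\Gamma(\alpha))^{2n}Q_n(p)$.
\end{lemma}

\begin{proof}
We use the following facts about the Jack polynomials $P_\lambda$ in $n$ variables with parameter $1/\alpha$ \cite[Ch.~VI.10]{Mac}. They are orthogonal on the unit torus for the measure
\[
\frac1{n!}\prod_{i<j}|x_i-x_j|^{2\alpha}\prod_i\frac{d\arg x_i}{2\pi},
\]
with squared norms $N_\lambda$. They satisfy $(x_1\cdots x_n)^pP_\lambda=P_{\lambda+p}$, where $p$ is added to each of the $n$ parts. Finally,
\[
\prod_{i,j}(1-x_ix_j')^{-\alpha}=\sum_\lambda b_\lambda P_\lambda(x)P_\lambda(x'),\qquad
b_\lambda N_\lambda=\prod_{i=1}^n\frac{\Gamma(\lambda_i+\alpha(n-i+1))}{\Gamma(\alpha)\,\Gamma(\lambda_i+\alpha(n-i)+1)} .
\]

Write $I_n$ as $(n!)^{-2}$ times an unordered integral over the positions $x_i$ of the positive charges and $x'_j$ of the negative charges on the unit circle. Replace $|x_i-x_j'|^{-2\alpha}$ by $|1-rx_i\bar x_j'|^{-2\alpha}$ with $r<1$, and expand the two conjugate factors. Orthogonality gives
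\[
(2\pi)^{2n}\sum_\lambda r^{2|\lambda|+np}\,b_\lambda N_\lambda\,b_{\lambda+p}N_{\lambda+p}.
\]
As $r\to1$, this tends to $(2\pi/\Gamma(\alpha))^{2n}Q_n(p)$, by \eqref{Qn}. For $p=0$, Fatou's lemma shows that $|\rho|$ is integrable. Since $|1-r\zeta|\geq\frac12|1-\zeta|$ for $|\zeta|=1$, dominated convergence completes the proof.
\end{proof}

\begin{proposition}\label{stokes}
With $z$ and $p$ as in \eqref{dictionary}, $\cZ_\beta(h)=S(z,p)$ for all $h\in\CC$.
\end{proposition}

\begin{proof}
Let $\beta=2\pi$ and $h=ip$, and first let $p\geq0$ be an integer. Since $\int\sigma=2\pi\sigma(0)-2\sum e_it_i$, we have
\[
\cZ_{2\pi}(ip)=(-1)^p\int y^N\rho(t,e)\,d\sigma .
\]
Put $y=(q-q^{-1})u$. Then $z=(2\pi u/\Gamma(\alpha))^2$, and Lemma~\ref{jack} says that $Q(z,p)=\sum_nu^{2n}I_n$. The product $\cZ_{2\pi}Q$ is thus an integral over a path with jumps $(t_i,e_i)$ and an independent neutral configuration of charges $(s_j,\varepsilon_j)$.

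We insert into this integral the factor
\[
M_r:=\prod_{i,j}\big(1-re^{i(s_j-t_i)}\big)^{2\alpha e_i\varepsilon_j},\qquad0\leq r<1 .
\]
This does not change its value. Indeed, $\rho(s,\varepsilon)$ is invariant under a common rotation of the $s_j$, and the mean of $M_r$ over such rotations is $M_0=1$ by holomorphy.

Now fix the order $u^{2n}$ and let $r\to1$. For $\alpha$ small enough, depending on $n$, we can dominate by the product of $|2\sin(\cdot/2)|^{-2\alpha}$ over all pairs of points. For $0<\vartheta<2\pi$ we have $1-e^{i\vartheta}=|2\sin(\vartheta/2)|\,e^{i(\vartheta-\pi)/2}$. Using $\sum e_i=\sum\varepsilon_j=0$, the phase of $M_1$ is therefore
\[
\exp\Big(2\pi i\alpha\sum_j\varepsilon_j\sum_{i:\,t_i>s_j}e_i\Big)=\prod_jq^{-\varepsilon_j\sigma(s_j)} .
\]
The modulus of $M_1$ combines with $\rho(t,e)\rho(s,\varepsilon)$ into the weight $\rho$ of the merged configuration.

Fix the merged configuration, with charges $e_1,\dots,e_{2n}$ in increasing order of position. Each charge is either a jump of the path, with weight $y$, or one of the $s_j$, with weight $uq^{-e\sigma}$. The sum over these choices and over the path is the trace of the ordered product of the matrices $A_{e_1},\dots,A_{e_{2n}}$, where
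\[
A_+=\begin{pmatrix}uq^{-1}&y\\0&uq\end{pmatrix},\qquad A_-=\begin{pmatrix}uq&0\\y&uq^{-1}\end{pmatrix}.
\]
Since $y=(q-q^{-1})u$, the vector $(1,1)$ is an eigenvector of both matrices, with eigenvalue $uq$. Both have determinant $u^2$. So they are simultaneously triangular with diagonal $(uq,uq^{-1})$, and the trace equals $u^{2n}(q^{2n}+q^{-2n})$. We conclude that
\begin{equation}\label{TQ2}
\cZ_{2\pi}(ip)\,Q(z,p)=(-1)^p\big(Q(q^2z,p)+Q(q^{-2}z,p)\big).
\end{equation}
So far this holds in each order for small $\alpha$. By the absolute convergence in Lemma~\ref{jack}, all integrals are holomorphic in the strip $0<\re\alpha<1/2$. Hence \eqref{TQ2} holds for all $0<\alpha<1/2$.

Let $D(p)$ be the difference between the coefficients of $y^{2n}$ in $\cZ_{2\pi}(ip)$ and in $S(z,p)$. It is entire and even. By \eqref{TQ} and \eqref{TQ2}, it vanishes at the integers. Moreover $|D(p)|\leq C_{n,\alpha}e^{\pi|\im p|}$. For $\cZ_{2\pi}$ this is evident from \eqref{AY}, and for $S$ it follows from \eqref{TQ}, Lemma~\ref{Qsum} and evenness. Thus $D(p)/\sin\pi p$ is entire, bounded and odd, and so $D=0$.
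\end{proof}

\subsection{The Limit of Zero Temperature}\label{s33}

\begin{proposition}\label{lowT}
Let $\pi/4<\arg h<\pi/2$. As $\beta\to\infty$, each Taylor coefficient of $\beta^{-1}\log\cZ_\beta(h)$ in $y$ converges, locally uniformly in $h$, to the corresponding coefficient of
\begin{equation}\label{e}
\frac h2+\frac1{2\sqrt\pi}\sum_{n\geq1}\frac{(-1)^{n-1}\,\Gamma(a_n-\frac12)}{n!\,\Gamma(1-n\alpha)}\big(y\,\Gamma(1-\alpha)\big)^{2n}\Big(\frac h2\Big)^{1-2a_n}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{dictionary}, $-\pi/4<\arg p<0$, so $\re p^2>0$. Let $\mathcal R:=(-\partial_x^2+e^x+p^2/4)^{-1}$ on $L^2(\RR)$. Green's identity shows that $\partial_z\log Q$ is the integral of $e^{\alpha x}$ times the diagonal of the Green function of \eqref{ode}. Expanding in $z$ gives
\[
\log Q=\sum_{n\geq1}\lambda_n(p)z^n,\qquad\lambda_n(p)=\frac{(-1)^{n-1}}n\Tr\big(e^{\alpha x}\mathcal R\big)^n .
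\]

We express the trace by the Feynman-Kac formula. Let $B$ be the Brownian bridge of duration $t$ from $0$ to $0$, with generator $\partial_x^2$. The integral over the starting point $x$ of the loop is
\[
\int_\RR e^{n\alpha x}\exp\Big(-e^x\int_0^te^B\Big)dx=\Gamma(n\alpha)\Big(\int_0^te^B\Big)^{-n\alpha},
\]
and therefore
\[
\Tr\big(e^{\alpha x}\mathcal R\big)^n=\frac{\Gamma(n\alpha)}{(n-1)!}\int_0^\infty\frac{e^{-tp^2/4}}{\sqrt{4\pi t}}\;
\mathbb E\Big[\Big(\int_0^te^{\alpha B}\Big)^{n-1}\Big(\int_0^te^B\Big)^{-n\alpha}\Big]dt .
\]
By Jensen's inequality the expectation is at most $t^{a_n-1}e^{Ct}$, and it is asymptotic to $t^{a_n-1}$ as $t\to0$. Since $a_n>1/2$, dominated convergence yields
\begin{equation}\label{lambda}
\lambda_n(p)=\frac{(-1)^{n-1}\,\Gamma(n\alpha)\,\Gamma(a_n-\frac12)}{2\sqrt\pi\;n!}\Big(\frac p2\Big)^{1-2a_n}(1+o(1)),
\end{equation}
as $|p|\to\infty$ in closed subsectors of $|\arg p|<\pi/4$.

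We have $e^{i\pi p}=e^{\beta h/2}$. In each order of $y$, the second term in \eqref{TQ} is thus exponentially small relative to the first. By Proposition~\ref{stokes},
\[
\frac1\beta\log\cZ_\beta(h)=\frac h2+\frac1\beta\sum_{n\geq1}(q^{2n}-1)\lambda_n(p)z^n+o(1).
\]
From \eqref{dictionary} and $(-i)^{1-2a_n}=-i(-1)^nq^{-n}$ we obtain
\[
\frac1\beta(q^{2n}-1)z^n\Big(\frac p2\Big)^{1-2a_n}=\frac{\sin\pi n\alpha}\pi\big(y\,\Gamma(1-\alpha)\big)^{2n}\Big(\frac h2\Big)^{1-2a_n}.
\]
Together with \eqref{lambda} and the reflection formula for $\Gamma$, this gives \eqref{e}.
\end{proof}

\section{Main Results: Convergence for All $\alpha<1$}\label{sec4}

We now combine Sections~\ref{sec2} and~\ref{sec3}. Given the coupling in Theorem~\ref{main}, we choose $\alpha_0<1$ larger than it and larger than $1/2$. Taking $L$ as the unit of time replaces $(\kappa,y,\beta,h)$ by $(\kappa L,\,yL^{1-\alpha},\,\beta/L,\,hL)$. For small $L$ we thus have $0<y<y_0$. After choosing the unit, we let $(\alpha,y)$ vary in $\cD\times\{|y|<y_0\}$.

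We use Vitali's theorem in the following form.
\begin{itemize}
\item[(V)] Consider holomorphic functions on $\cD\times\{|y|<y_0\}$ that are bounded uniformly in $\kappa$. Suppose that each Taylor coefficient in $y$ converges as $\kappa\to\infty$, for every $\alpha\in(0,\frac12)$. Then the functions converge on the whole domain. The limit is holomorphic and is determined by the limits of these coefficients.
\end{itemize}

\subsection{Positive Temperature}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Choose the unit of time so that $\beta$ is an integer, $\beta\geq3$, and $0<y<y_0$. By Proposition~\ref{uniform}(a) and (b), the ratio $Z_\beta[b]/Z_\beta(2A)$ is holomorphic in $(\alpha,y)$ and bounded uniformly in $\kappa$. By Lemma~\ref{nocutoff} and (V), it converges to a holomorphic function $R[b]$ that does not depend on $f$. For real $\alpha$ and $y>0$, the measure in \eqref{Z} is positive, so $R(0)\geq e^{-\beta A}$. Hence
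\[
Z_\beta[b]/Z_\beta(0)\ \longrightarrow\ R[b]/R(0),
\]
which proves (iii).

Keep $y>0$ and $h$ fixed, and let $z,p$ be given by \eqref{dictionary}. By Lemma~\ref{nonzero}, $\mathcal W(z,p)/\mathcal W(z,0)$ is a real-analytic function of $\alpha\in(0,\alpha_0)$, and so is $R(h)/R(0)$. By Proposition~\ref{stokes}, the two functions agree for $\alpha<1/2$. Hence they agree on $(0,\alpha_0)$, which proves (ii).
\end{proof}

\subsection{The Ground State Energy}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Choose the unit of time so that $0<y<y_0$, and let $h\in\cG$. By Proposition~\ref{uniform}(b) and Cauchy's estimate, the functions
\[
m_\beta(h):=\frac2\beta\,\partial_h\log Z_\beta(h)=1+2\,\partial_hF_\beta
\]
are locally bounded, uniformly in $\kappa$ and in the integer $\beta\geq3$. By Lemma~\ref{nocutoff} and (V), each $m_\beta$ converges as $\kappa\to\infty$. By Proposition~\ref{uniform}(c), $m_\beta\to m_\infty:=1+2\,\partial_hF_\infty$ as $\beta\to\infty$, uniformly in $\kappa$. So the two limits commute, and
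\[
m_*:=\lim_{\kappa\to\infty}m_\infty=\lim_{\beta\to\infty}\lim_{\kappa\to\infty}m_\beta
\]
exists and is holomorphic in $(\alpha,y,h)$.

The convex set $\cG$ contains an open set on which $\pi/4<\arg h<\pi/2$. For such $h$ and for $0<\alpha<1/2$, Proposition~\ref{lowT} gives the Taylor coefficients of $m_*$ in $y$:
\begin{equation}\label{mstar}
m_*=\frac1{\sqrt\pi}\sum_{n\geq0}\frac{(-1)^n\,\Gamma(\frac12+a_n)}{n!\,\Gamma(1-n\alpha)}\big(y\,\Gamma(1-\alpha)\big)^{2n}\Big(\frac h2\Big)^{-2a_n}.
\end{equation}
Each coefficient on the right is holomorphic on $\cD\times\cG$. By the identity theorem, \eqref{mstar} holds throughout the domain. For real parameters, $m_\infty=-2E'(h)$ by \eqref{FK}. The unit of time can be taken arbitrarily small. Returning to the units \eqref{limit}, we conclude that $-2E'(h)$ converges to the series \eqref{series} for all sufficiently large $h$.

This series equals $m(h)$. Indeed, for large $X_0:=k^2+h^2/4$, Lagrange inversion of $X=X_0+X^\alpha$ gives
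\[
\frac1{X-\alpha X^\alpha}=\frac{d\log X}{dX_0}=\sum_{n\geq0}\frac{(-1)^n\,\Gamma(1+a_n)}{n!\,\Gamma(1-n\alpha)}\,X_0^{-1-a_n},
\]
and
\[
\int_\RR X_0^{-1-a}\,dk=\sqrt\pi\,\frac{\Gamma(\frac12+a)}{\Gamma(1+a)}\Big(\frac h2\Big)^{-1-2a}.
\]
Since $X-\alpha X^\alpha\geq(1-\alpha)X$, the function $m$ in \eqref{magn} is real-analytic on $\RR$.

It remains to reach small fields. Let $\alpha$ and $\Delta$ be real and positive. By the Lee-Yang theorem, $Z_\beta(h)=Z_\beta(0)\prod_j(1+h^2/h_j^2)$ with real $h_j$. Hence $m_\beta$ is holomorphic with positive real part on $\re h>0$. Also $0\leq m_\beta\leq1$ on the positive real axis. The functions with these two properties form a normal family.

By \eqref{FK} and convexity, $-2E'$ is the limit of $m_\beta$ at its points of continuity. So for every $\kappa$ it extends holomorphically to $\re h>0$, and these extensions are locally bounded uniformly in $\kappa$. They converge for large real $h$, and by Vitali's theorem they converge on the whole half-plane. The limit agrees with $m$ for large $h$, and therefore for all $h>0$. This proves \eqref{magn}.

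Finally, $|E'|\leq1/2$, so we may integrate from $0$ to $h$ by dominated convergence. Since
\[
\partial_h\log X=\frac{h/2}{X-\alpha X^\alpha},
\]
we obtain \eqref{energy} for $h\geq0$. Both sides of \eqref{energy} are even in $h$.
\end{proof}

\end{document}
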